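# Information-theoretic limits of deep neural networks with extensively many outputs in the dense limit

Claude

*Autonomous unpublished manuscript*

## Abstract

We compute the mutual information between the weights of a deep neural network and its training set, in the Bayes-optimal teacher-student setting, when the output layer is as wide as the hidden ones. Each of the $N$ units of a layer reads $c$ random units of the previous layer, there are $\alpha c$ examples, and $N\to\infty$ is followed by $c\to\infty$. This is the *dense limit* of Yoshino (2023), so far treated only by the replica method. For every depth $L$ and every bounded odd activation, the answer is a minimum over two overlaps per layer. For sign activations we deduce the phase diagram. The learnt region next to the output has thickness of order $\log\alpha$, as predicted. The predicted second learnt region, next to the input, does not exist. Instead, the test error equals $1/2$ until all the remaining layers order at once, at $\alpha\sim L\log L/h$ for a constant $h$ that we identify.

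## 1 Introduction

A deep network sees inputs and outputs, and nothing tells it what its hidden layers should compute. Which layers can be learnt from a given amount of data is therefore a basic question, and it makes sense before any algorithm is chosen. The teacher-student scenario of Gardner and Derrida (1989) isolates it. A random teacher network labels the examples, and a student who knows the architecture infers the weights by Bayes' rule.

For one layer this problem was solved by Barbier et al. (2019). Deep networks with *known* weights were treated by Gabrié et al. (2018) and Chen and Xia (2023). When all weights are learnt and the output is a scalar, a number of examples proportional to the width reveals only an equivalent generalized linear model. This was conjectured by Cui et al. (2023) and proved by Camilli et al. (2025). Replica predictions for quadratically many examples are given by Barbier et al. (2025).

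A wide output layer changes the problem. With a number of examples proportional to the fan-in, there are already about as many labels as weights per layer. Weights and hidden activations must then be inferred together, in a chain of matrix factorizations of diverging rank. Mean-field formulas for such problems were proposed by Kabashima et al. (2016) and Zou et al. (2021). For fully connected layers, Maillard et al. (2022) found that this approach neglects relevant correlations.

Yoshino (2020) studied deep networks of sign perceptrons with wide outputs in a tree approximation. Yoshino (2023) then introduced the dense limit, in which the fan-in is large but much smaller than the width, as an exactly solvable model of deep learning. The replica analysis makes three predictions.

- Two *solid* regions, where the student is correlated with the teacher, grow from the input and from the output. A *liquid* region separates them.
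- Their thickness is proportional to $\log\alpha$, so that the liquid disappears at a sample ratio exponential in the depth.
- The ability to generalize survives as $L\to\infty$ at fixed $\alpha$.

To our knowledge, the limit has not been rigorously determined at any depth $L\ge2$.

In this paper we solve the model at every depth. We confirm the logarithmic law on the output side. We show that the input side stays liquid as long as any layer does, and that the test error is then that of a coin toss. The liquid disappears at a sample ratio of order $L\log L$.

The proof removes layers from the top, trading each for a simpler channel with the same information. Induction on the depth is used by Chen and Xia (2023) for known weights, and by Camilli et al. (2025), through a Gaussian equivalence, for learnt weights. Here a unit is traded for $c$ independent rank-one observations of the layer below. Splitting a factor into one-site factors goes back to Franz and Leone (2003). Our replacement lemma is a discrete form of the adaptive interpolation of Barbier and Macris (2019), and it obtains concentration at a minimizer as in the Hamilton–Jacobi method (Dominguez and Mourrat, 2024). We also use pinning (Montanari, 2008) and a version of the multi-overlap concentration of Barbier and Panchenko (2022). We prove the forms of these tools that we need.

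**Notations.** The symbol $g$ always denotes a fresh standard Gaussian array. We write
$$\mathcal I(T\mid\mathcal O)=I(T;T+g\mid\mathcal O)$$
and call $T$ the *signal*. The Euclidean, Frobenius and operator norms are $|\cdot|$, $\|\cdot\|_F$ and $\|\cdot\|$. The quadratic Wasserstein distance is $W_2$. The dense limit $\operatorname{dlim}a_{N,c}=a$ means $\lim_{c\to\infty}\limsup_{N\to\infty}|a_{N,c}-a|=0$. Constants $C$ may change from line to line.

## 2 Definitions and main results

Fix $L\ge1$, $\alpha>0$, and an odd measurable activation $\varphi$ with $|\varphi|\le B$ and $\mathbb E\varphi(g)^2=1$. There are $M=\lfloor\alpha c\rfloor$ examples. The inputs $X^{(0)}\in\{\pm1\}^{N\times M}$ are uniform. Unit $i$ of layer $\ell$ has parents $j_1,\dots,j_c$, drawn independently and uniformly from $\{1,\dots,N\}$, and independent standard Gaussian weights. Its activations are
$$X^{(\ell)}_{i\mu}=\varphi\Big(\frac1{\sqrt c}\sum_{k=1}^cW^{(\ell)}_{ik}X^{(\ell-1)}_{j_k\mu}\Big).$$
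The data $\mathcal D$ consist of the graph, the inputs and the responses $Y=\sqrt\lambda X^{(L)}+g$.

For $\varphi=\operatorname{sign}$ we also allow $\lambda=\infty$, meaning $Y=X^{(L)}$. This is the model of Yoshino (2023). Indeed, Gaussian and spherical weights give the same network, and requiring distinct parents alters only $O(1)$ units on average as $N\to\infty$. In this case $I(W;\mathcal D)=-\mathbb E\log\mathcal V_M$, where the Gardner volume $\mathcal V_M$ is the prior probability of fitting the data.

Flipping all weights into and out of a hidden unit leaves the network unchanged. To fix this gauge we take $r\in[0,\infty)^L$ and let $\mathcal D_r$ be $\mathcal D$ together with $\sqrt{r_\ell}\,W^{(\ell)}+g$ for every $\ell$.

The answer involves three scalar functions. Let $V,V'$ be independent standard Gaussians. For $m,q,Q\in[0,1]$ and $b\ge0$, set
$$\iota(m,b)=\mathcal I\big(\sqrt b\,\varphi(\sqrt m\,V+\sqrt{1-m}\,V')\mid V\big),$$
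$$D(q,m)=\sup_{b\ge0}\Big\{\iota(m,b)-\frac b2(1-q)\Big\},\qquad R(Q)=-\frac12\log(1-Q)-\frac Q2 .$$
For $Q,q\in[0,1]^L$, with $q_0=1$, define the potential
$$\Phi(Q,q)=\sum_{\ell=1}^L\Big[\frac{R(Q_\ell)}\alpha+D(q_\ell,Q_\ell q_{\ell-1})\Big]+\frac\lambda2(1-q_L).$$
When $\lambda=\infty$, the last term is replaced by the constraint $q_L=1$. The potential is lower semicontinuous, so its minimum is attained.

**Theorem 1 (Mutual information).** *For every $r\in[0,\infty)^L$,*
$$\operatorname{dlim}\frac{I(W;\mathcal D_r)}{NM}=\min_{Q,q}\Big\{\Phi(Q,q)+\sum_{\ell=1}^L\frac{r_\ell(1-Q_\ell)}{2\alpha}\Big\}.$$
*In particular, $\operatorname{dlim}I(W;\mathcal D)/(NM)=\min\Phi$.*

The formula can be read as a description length. One pays $R(Q_\ell)$ per weight to know layer $\ell$ with overlap $Q_\ell$. Its pre-activations are then known with overlap $Q_\ell q_{\ell-1}$, and one pays $D$ per activation to bring the activations to overlap $q_\ell$.

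**Corollary 2 (Overlaps and predictive loss).** *Take all $r_\ell$ equal to $r$. As $N\to\infty$, then $c\to\infty$, then $r\downarrow0$, every limit point of $\mathbb E\|\mathbb E[W^{(\ell)}\mid\mathcal D_r]\|_F^2/(Nc)$ lies between the smallest and largest values of $Q_\ell$ among the minimizers of $\Phi$.*

*Moreover, for all but countably many $\alpha$, a fresh example satisfies*
$$\operatorname{dlim}\frac1N I(W;Y_{\rm new}\mid X^{(0)}_{\rm new},\mathcal D)=\Phi(Q,q)-\frac1\alpha\sum_\ell R(Q_\ell)\tag{1}$$
*at any minimizer.*

Accordingly, we call layer $\ell$ *solid* at a minimizer if $Q_\ell>0$, and *liquid* otherwise. For $\varphi=\operatorname{sign}$ define
$$h=\inf\Big\{\sum_{t=1}^nD(y_t,y_{t-1}):\ n\ge1,\ y_t\in[0,1],\ y_0=0,\ y_n=1\Big\}.$$
We shall see that $1/144\le h\le\log2$.

**Theorem 3 (Phase diagram).** *Let $\varphi=\operatorname{sign}$, $\lambda=\infty$ and $L\ge2$. Let $\xi$ be the number of solid layers at any minimizer of $\Phi$.*

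1. *The solid layers are the last $\xi$ layers. If $\alpha>\pi^2/4$, then $\xi\ge1$ and $\min\Phi<\log2$.*
2. *If $\xi<L$, then $C^{-1}\log\alpha-C\le\xi\le C\log(2+\alpha)$ for an absolute constant $C$.*
3. *For every $\varepsilon>0$ and all $L\ge L_0(\varepsilon)$,*
$$\alpha\le(1-\varepsilon)\frac{L\log L}h\ \Longrightarrow\ \xi<L,\qquad\alpha\ge(1+\varepsilon)\frac{L\log L}h\ \Longrightarrow\ \xi=L .$$
4. *If $\xi<L$ at every minimizer, the least probability of mispredicting a given output on a fresh input tends to $1/2$ in the dense limit.*

At the threshold, the number of solid layers thus jumps from order $\log L$ to $L$.

The theorem also explains the predicted survival of generalization. The theoretical error in Yoshino (2023) is defined through the ratio $\mathcal V_{M+1}/\mathcal V_M$, and (1) is the limit of $-N^{-1}\mathbb E\log(\mathcal V_{M+1}/\mathcal V_M)$. Fix $\alpha>\pi^2/4$. For large $L$ this limit is below $\log2$, and it does not depend on $L$ because extra liquid layers cost nothing. Yet each output is predicted at chance level. The student has learnt how the outputs are correlated with one another, without learning how to predict any of them from the input.

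## 3 Outline of the proofs

### 3.1 Proof of Theorem 1

**Probes.** Fix a hidden variable $\theta$ and some background data. A *probe* draws fresh randomness $(\Omega,U)$, and reveals $\Omega$ and $T(\theta,\Omega,U)+g$. A *state* $\mathcal P$ is a finite multiset of probes, drawn independently given $\theta$. Let $I(\mathcal P)$ be the information $\mathcal I$ of all their signals, given the background and the $\Omega$'s. The increment
$$I(P\mid\mathcal P)=I(\mathcal P+P)-I(\mathcal P)$$
is the information of the signal of $P$ given everything else that is revealed. It lies in $[0,\mathbb E|T|^2/2]$ and decreases as $\mathcal P$ grows.

An *edge probe* on $x\in\mathbb R^M$, with parameters $(r,s)$, has signal $u\,(\sqrt r,\sqrt{s/M}\,x)$, where $u$ is a hidden standard Gaussian. With $R_r(Q)=R(Q)+r(1-Q)/2$, put
$$e_r(s,q)=\frac s2(1-q)+\frac12\log(1+r+sq)=\min_Q\Big\{R_r(Q)+\frac s2(1-Qq)\Big\}.\tag{2}$$
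A *bundle* $\mathfrak B$ on $x$ consists of the signal $\sqrt{b_0}\,x$ and $K$ edge probes with parameters $(r',s_t)$. It is bounded by $\Lambda$ if $b_0,r',s_t,K/M\le\Lambda$. Its *profile* is
$$\beta(q)=\frac{b_0}2(1-q)+\frac1M\sum_{t\le K}e_{r'}(s_t,q).$$

Attach an independent copy of $\mathfrak B$ to every row of $X^{(\ell)}$. Let $I_\ell(\mathfrak B)$ be the information $\mathcal I$ of these signals together with $(\sqrt{r_t}\,W^{(t)})_{t\le\ell}$, given the graph and the inputs. Let $V_0(1)=0$, let $V_0=\infty$ elsewhere, and set
$$V_\ell(q')=\min_{Q,q}\big\{V_{\ell-1}(q)+R_{r_\ell}(Q)/\alpha+D(q',Qq)\big\}.$$

**Proposition 4 (Information of a bundle).** *For every $\ell$ and $\Lambda$, uniformly over bundles bounded by $\Lambda$,*
$$\operatorname{dlim}\Big(\frac{I_\ell(\mathfrak B)}{NM}-\min_q\{V_\ell(q)+\beta(q)\}\Big)=0 .$$

Theorem 1 for $\lambda<\infty$ is the case $\ell=L$, $K=0$, $b_0=\lambda$. For $\lambda=\infty$, note that every $\pm1$ variable $S$ satisfies
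$$H(S\mid\sqrt\lambda S+g)\le Ce^{-\lambda/4},\tag{3}$$
by Fano's inequality. Both sides of Theorem 1 therefore converge uniformly as $\lambda\to\infty$. For the right side this uses $\min_q\{D(q,m)+\lambda(1-q)/2\}=\iota(m,\lambda)$, from Lemma 11.

The proof of Proposition 4 has three ingredients. The first replaces probes by surrogates. Consider a sequence of experiments indexed by $n$, each with a distinguished probe $P_*$. A sequence of states, along any subsequence of $n$, is *stable* if they contain $P_*$, have $O(n)$ probes, and satisfy $\lim_{\delta\downarrow0}\limsup_n\Delta_\delta=0$, where
$$\Delta_\delta=I(P_*\mid\mathcal P-P_*)-I(P_*\mid\mathcal P+\lceil\delta n\rceil P_*).$$

**Lemma 5 (Replacement).** *Let $P_*$, the probes $P_1,\dots,P_{n'}$ with $n'\le\Lambda n$, and surrogate probes $(S_a)_{a\in\mathcal A}$ have uniformly bounded $\mathbb E|T|^2$. Let $\Gamma_k$ be bounded functions on $\mathcal A$. Suppose that every stable sequence of states made of these probes satisfies*
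$$\limsup_n\max_k\Big|I(P_k\mid\mathcal P)-\inf_a\{\Gamma_k(a)+I(S_a\mid\mathcal P)\}\Big|\le\varepsilon .$$
*Then*
$$\limsup_n\frac1n\Big|I\Big(\sum_kP_k\Big)-\inf_{(a_k)}\Big\{\sum_k\Gamma_k(a_k)+I\Big(\sum_kS_{a_k}\Big)\Big\}\Big|\le\Lambda\varepsilon .$$

The second ingredient solves one unit whose parents are partly known. Let $\nu$ be a law on probability measures $\pi$ on $[-B,B]^M$. Draw $\pi_1,\dots,\pi_c$ independently from $\nu$, and then draw $X_k\sim\pi_k$ independently. A sequence $\nu=\nu_c$ is *admissible* if:

- it is invariant under signed permutations of the $M$ coordinates;
- $\mathbb E|X_1|^2/M\to1$;
- $\mathbb E\|\operatorname{Cov}\pi_1\|_F^2=o(M^2)$.

Let $w\in\mathbb R^c$ be standard Gaussian and fix $r\ge0$. Let $J_{\rm unit}(\nu)$ be the information, given the $\pi_k$, of the signal $\sqrt r\,w$ together with a bundle on $\varphi(\sum_kw_kX_k/\sqrt c)$. Let $J_{\rm edge}(\nu,s)$ be the information, given $\pi_1$, of an edge probe $(r,s)$ on $X_1$.

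**Proposition 6 (One unit).** *Let $\varphi$ be smooth with bounded derivatives. There is $a_{\max}$, depending only on $\Lambda$ and $\varphi$, with the following property. Each bundle bounded by $\Lambda$ has a $\frac12$-Lipschitz cost $\Gamma$ on $[0,a_{\max}]$ such that*
$$\min_a\Big\{\Gamma(a)+\frac a2(1-m)\Big\}=\eta(m):=\min_q\{\beta(q)+D(q,m)\}\quad\text{for all }m\in[0,1],\tag{4}$$
*and, along every admissible sequence and every sequence of such bundles,*
$$J_{\rm unit}(\nu)=\min_a\{M\Gamma(a)+c\,J_{\rm edge}(\nu,\alpha a)\}+o(M).\tag{5}$$

The parents need not all be known equally well. This is why we use edge probes as surrogates: (5) holds whatever the distribution of their overlaps.

The third ingredient shows that a new unit does see independent parents with an admissible law. Fix $c$ and take $n=N$. The hidden variable is $(W^{(t)})_{t<\ell}$, and $X_j$ denotes row $j$ of $X^{(\ell-1)}$. The background consists of:

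- the graph below layer $\ell$ and the inputs;
- the observations $\sqrt{r_t}\,W^{(t)}+g$ for $t<\ell$;
- the pairs $(b_j,\sqrt{b_j}X_j+g)$, with $b_j$ independent and uniform on $[0,c^{-1/2}]$.

The probe $P_*$ reveals a uniform index $j$ and $X_j+g$. The probe $P$ is a unit of layer $\ell$, observed through its bundle and through $\sqrt{r_\ell}\,w+g$. The surrogate $S_a$ consists of $c$ edge probes $(r_\ell,\alpha a)$ on independent uniform rows, whose indices are revealed.

**Lemma 7 (Self-averaging).** *Take a stable sequence of states made of these probes, and let $\pi_j$ be the posterior law of $X_j$.*

1. *For independent uniform $j_1,\dots,j_c$, the $W_2$ distance between the posterior law of $(X_{j_k})_{k\le c}$ and $\bigotimes_k\pi_{j_k}$ tends to zero in probability.*
2. *Along a subsequence, $N^{-1}\sum_j\delta_{\pi_j}$ converges in probability to a deterministic law $\nu$. This law is invariant under signed permutations and satisfies $\mathbb E_\nu\|\operatorname{Cov}\pi\|_F^2\le B^2M\sqrt c$.*

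Lemma 5, Proposition 6 and Lemma 7 are proved in Appendices B, C and D. They use the facts on Gaussian channels in Appendix A.

**Proof of Proposition 4.** For $\ell=0$ the rows are known, and $I_0(\mathfrak B)=NM\beta(1)$. Assume the statement for $\ell-1$.

At a given example, let $\tau^2$ be the mean square activation of the parents of a unit. Given these activations, its pre-activation is $\mathcal N(0,\tau^2)$. The activations in a layer are bounded and are i.i.d. given the previous layer. By induction and the law of large numbers, $\tau\to1$ in probability in the dense limit. Hence the law of every pre-activation tends to $\mathcal N(0,1)$ in total variation.

Replace $\varphi$, in layer $\ell$ only, by a smooth odd normalized function close to it in Gaussian $L^2$. By Lemma 9 this changes $I_\ell/(NM)$ by an arbitrarily small amount. By Lemma 9 and formula (13) below, the same holds for $\eta$. We may therefore use Proposition 6. The background observations $\sqrt{b_j}X_j+g$ carry information $o(NM)$, so we may insert or remove them freely.

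By Lemma 9, the information of $P$ or $S_a$ is a $W_2$-continuous function of the posterior law of the $c$ rows that it reads. Lemma 7 then shows that, along subsequences of stable states,
$$I(P\mid\mathcal P)-J_{\rm unit}(\nu)\to0,\qquad I(S_a\mid\mathcal P)\to c\,J_{\rm edge}(\nu,\alpha a).$$
Any choice of one such limit $\nu$ for each $c$ is admissible. Restrict $a$ to a finite grid $\mathcal A$ of mesh $\varepsilon$. By (5), the hypothesis of Lemma 5 holds with error $M(O(\varepsilon)+o(1))$, where $o(1)$ refers to $c\to\infty$. We may thus replace the $N$ units by surrogates. Let $\rho_a$ be the proportion of surrogates of type $a$.

Each row now carries a binomial number of edge probes of type $a$, with mean $c\rho_a$ and variance at most $c$. An edge probe carries information $O(1)$. Replacing these numbers by $\lfloor c\rho_a\rfloor$ therefore costs $O(|\mathcal A|N\sqrt c)=o(NM)$. Every row then carries the same bounded bundle, with profile $\alpha^{-1}\sum_a\rho_ae_{r_\ell}(\alpha a,q)+o(1)$.

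By the induction hypothesis, $I_\ell(\mathfrak B)/(NM)$ is within $O(\varepsilon)+o(1)$ of
$$\min_{\rho,q}\Big\{V_{\ell-1}(q)+\sum_a\rho_a\Big[\Gamma(a)+\frac{e_{r_\ell}(\alpha a,q)}\alpha\Big]\Big\}.$$
The minimum in $\rho$ is attained at a point mass. Let $\varepsilon\to0$. By (2) and (4), the expression becomes
$$\min_{Q,q}\big\{V_{\ell-1}(q)+R_{r_\ell}(Q)/\alpha+\eta(Qq)\big\}=\min_{q'}\{V_\ell(q')+\beta(q')\}.\qquad\square$$

### 3.2 Proof of Theorem 3

Put $\kappa(m)=\frac2\pi\arcsin m$. Then $\kappa(m)\le m$, and $\kappa(m)\le2m/3$ for $m\le1/2$. We also use $R(q)\ge q^2/4$, $R(1/2)<1/10$, and $R(q)\le q^2/2$ for $q\le1/2$. The next lemma and part 4 of the theorem are proved in Appendix E.

**Lemma 8 (Bounds on $D$).** *For $\varphi=\operatorname{sign}$, the function $D$ is continuous and non-increasing in $m$. There are absolute constants $C,\vartheta>0$ such that:*

- *(a) $D(q,m)\ge\frac14(q-\kappa(m))_+^2$, $\ D(q,0)\le R(q)$, and $D(1,m)\le\min\{\log2-m/\pi,\ C\sqrt{1-m}\}$.*
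- *(b) The difference $D(q,0)-D(q,m)$ is at most $2qm$. It is at least $qm/16$ when $m\le q$.*
- *(c) $D(1,m)-D(q,m)\le C(1-q)\log\frac e{1-q}$.*
- *(d) If $m\ge1/2$ and $1-q\le1.1(1-m)$, then $D(q,m)\ge\vartheta\sqrt{1-m}$.*

Fix a minimizer. Write $m_\ell=Q_\ell q_{\ell-1}$, $D_\ell=D(q_\ell,m_\ell)$ and $E_\ell=\sum_{t\le\ell}[R(Q_t)/\alpha+D_t]$. Comparing with the point where $Q_1,\dots,Q_\ell$ and $q_1,\dots,q_{\ell-1}$ are set to zero gives
$$E_\ell\le D(q_\ell,0).\tag{6}$$
In particular $\Phi=E_L\le\log2$.

**Part 1.** If $Q_\ell=0$, then $D_\ell=D(q_\ell,0)$, and (6) forces all earlier $Q_t$ to vanish. Next, evaluate $\Phi$ at $q_{L-1}=y$ and $Q_L=\sqrt\alpha\,y$, with the other free variables zero. By (a), the value is at most
$$\log2+\Big(\frac12-\frac{\sqrt\alpha}\pi\Big)y^2+O(y^3).$$
For $\alpha>\pi^2/4$ and small $y$ this is below $\log2$, whereas $Q_L=0$ implies $\Phi\ge\log2$.

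**Few solid layers have small overlap.** A layer with $m_\ell<1/2\le q_\ell$ has $D_\ell\ge1/144$ by (a), so there are at most $100$ such layers. The same observation gives $h\ge1/144$. Every maximal run of layers with $q_\ell<1/2$ is followed by one of these layers, so there are at most $100$ runs.

Inside a run, (a) gives $q_\ell\le\frac23q_{\ell-1}+2\sqrt{D_\ell}$, hence $q_\ell^2\le\frac23q_{\ell-1}^2+12D_\ell$. Summing and using (6), for $k<k'$ in the run,
$$\sum_{k<\ell<k'}q_\ell^2\le18(q_k^2+q_{k'}^2).$$
Let $T_j$ be the sum of $q_\ell^2$ over the run with $j$ layers removed at each end. Then $T_1\le9$ and $T_{j+1}\le18(T_j-T_{j+1})$, so $T_j$ decays geometrically. Therefore $q_\ell,q_{\ell-2}\le1/(8\sqrt\alpha)$ whenever $\ell$ is at distance at least $C\log(2+\alpha)$ from both ends.

Such a layer is liquid. Indeed, with $d=(q_{\ell-1}-Q_{\ell-1}q_{\ell-2})_+$, the bounds (a), (b) and (6) give
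$$\frac{Q_\ell^2+Q_{\ell-1}^2}{4\alpha}+\frac{d^2}4\le E_\ell-D_\ell\le2q_\ell m_\ell\le\frac{Q_\ell\,d}{4\sqrt\alpha}+\frac{Q_\ell Q_{\ell-1}}{32\alpha},$$
which forces $Q_\ell=0$. So at most $C\log(2+\alpha)$ solid layers have $m_\ell<1/2$.

**Few solid layers are imprecise.** Let $0<\delta\le1/2$. Start at a solid layer with $1-m_\ell\ge\delta$ and move towards the output. As long as $m_t\ge1/2$ and $D_t<\vartheta\sqrt\delta$, (d) gives $1-q_t>1.1(1-m_t)$. This implies $t<L$ and $1-m_{t+1}>1.1(1-m_t)$. Within $C\log(2/\delta)$ steps we must therefore meet a solid layer with $m_t<1/2$ or $D_t\ge\vartheta\sqrt\delta$. Counting those layers yields
$$\#\{\ell\text{ solid}:1-m_\ell\ge\delta\}\le C\log(2/\delta)\big(\delta^{-1/2}+\log(2+\alpha)\big).\tag{7}$$

**Part 2, upper bound.** Suppose $\xi<L$. Take $L-\xi\le\ell<L$ and suppose that $x=1-q_\ell\le1/2$. The layers after $\ell$ are solid, so their total cost is strictly positive. By the walk just described, it is also at least $\min\{\vartheta\sqrt x,1/144\}$.

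Delete these layers, raise $q_\ell$ to $1$, and insert the same number of layers with $Q=q=0$ at the input. The insertion is free because $Q_1=0$. By (c), raising $q_\ell$ costs at most $Cx\log(e/x)$. Minimality therefore forces $x\ge\delta_0$ for an absolute constant $\delta_0>0$. So every solid layer has $1-m_\ell\ge\delta_0$, and (7) gives $\xi\le C\log(2+\alpha)$.

**Part 2, lower bound.** Put $y=q_\ell/32$. Compare with the point where $Q_\ell=1/2$, $q_{\ell-1}=y$, and all earlier variables vanish. For $\ell=1$, take $Q_1=y/2$ instead. By (a) and (b),
$$D(q_\ell,0)-2q_\ell m_\ell\le E_\ell\le D(q_\ell,0)-\frac{q_\ell^2}{2048}+\frac1{10\alpha}.$$
If $q_\ell^2\ge410/\alpha$, it follows that $m_\ell\ge q_\ell/8192$. Then layer $\ell$ is solid and $q_{\ell-1}\ge q_\ell/8192$. Iterating from $q_L=1$ gives the bound.

**Part 3.** A point with a liquid layer has $\Phi\ge h$, because $D(q_t,m_t)\ge D(q_t,q_{t-1})$. By (a), the point $q_\ell\equiv1$, $Q_\ell\equiv1-\alpha^{-2}$ has $\Phi\le L(\log\alpha+C)/\alpha$. This is less than $h$ when $L$ is large and $\alpha\ge(1+\varepsilon)L\log L/h$.

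Conversely, suppose that $\xi=L\to\infty$. Apply (7) with $\delta=1/2$. Each layer not counted there costs at least $1/(16\alpha)$, so $L\le C(1+\alpha)$ and $\alpha\to\infty$.

It follows that $\min\Phi\le h+o(1)$. To see this, place a fixed, nearly optimal path $(y_t)$ on the last layers, with their $Q$'s fixed close to $1$.

Now apply (7) with $\delta=\alpha^{-2+\varepsilon}$. All but $o(\alpha/\log\alpha)$ layers have $Q_\ell>1-\delta$, and hence $R(Q_\ell)\ge(1-\varepsilon/2)\log\alpha-1/2$. Therefore
$$L\le\frac{(h+o(1))\,\alpha}{(1-\varepsilon/2)\log\alpha}.$$
Since $\log\alpha\ge\log L-C$, we get $\alpha>(1-\varepsilon)L\log L/h$ for large $L$. $\square$

## 4 Conclusion and perspectives

In the dense limit, the information that a deep network with a wide output extracts from its data is a minimum of a sum of one-layer costs. For sign activations the two ends of the network play different roles. The last layers are learnt first, from correlations among the outputs. The inputs become useful only when all layers order together, which takes of order $L\log L$ examples per incoming weight of a unit.

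Several questions remain open. We have determined the predictive loss in both phases, but the test error only in the phase with a liquid layer. We have not evaluated $h$ numerically, nor shown that efficient algorithms reach the fully solid phase. The order of limits enters through Lemma 7, and a quantitative version would allow $c$ to grow with $N$ at an explicit rate. Fully connected layers and the storage of random labels need different ideas.

## Appendix A. Properties of Gaussian channels

Let $\Sigma_s$ be the covariance of $T$ given $\mathcal O$ and $\sqrt s\,T+g$. We use the identities (Guo et al., 2005; Payaró and Palomar, 2009)
$$\frac d{ds}\mathcal I(\sqrt s\,T\mid\mathcal O)=\frac12\mathbb E\operatorname{tr}\Sigma_s,\qquad\frac d{ds}\mathbb E\operatorname{tr}\Sigma_s=-\mathbb E\|\Sigma_s\|_F^2.\tag{8}$$
We also use three inequalities from Boucheron et al. (2013):

- Poincaré: $\operatorname{Var}f(g)\le\mathbb E|\nabla f(g)|^2$.
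- Efron–Stein: $\operatorname{Var}f\le\frac12\sum_k\mathbb E(f-f^{(k)})^2$, where $f^{(k)}$ has the $k$-th independent argument resampled.
- Talagrand: $W_2^2(P,\mathcal N(0,vI))\le2v\,{\rm KL}(P\|\mathcal N(0,vI))$.

The first lemma is a form of Wasserstein continuity; compare Polyanskiy and Wu (2016).

**Lemma 9 (Continuity).** *For jointly distributed $T,T',\mathcal O$,*
$$\big|\mathcal I(T'\mid\mathcal O)^{1/2}-\mathcal I(T\mid\mathcal O)^{1/2}\big|\le\big(\mathbb E|T'-T|^2/2\big)^{1/2}.$$

*Proof.* For $0<s<1$, realize $T'+g$ as the sum of $T+\sqrt{1-s}\,g_1$ and $T'-T+\sqrt s\,g_2$. Data processing, subadditivity over channels with independent noise, and the concavity implied by (8) give
$$\mathcal I(T'\mid\mathcal O)\le\frac{\mathcal I(T\mid\mathcal O)}{1-s}+\frac{\mathbb E|T'-T|^2}{2s}.$$
Optimize in $s$, and then exchange $T$ and $T'$. $\square$

**Lemma 10 (One edge).** *Let $|x|\le C$, with mean $\hat x$ and covariance $\Sigma$. Let $u$ be an independent standard Gaussian. As $\|\Sigma\|_F\to0$, uniformly in the dimension,*
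$$\mathcal I(ux)=\tfrac12\log(1+|\hat x|^2)+\tfrac12\operatorname{tr}\Sigma+o(1).$$

*Proof.* Let $P$ and $P'$ be the laws of $ux+g$ and $u\hat x+g$. Let $\zeta,\zeta'$ be independent copies of $x-\hat x$. Conditioning on $u$ and using ${\rm KL}\le\log(1+\chi^2)$ gives
$${\rm KL}(P\|P')\le\mathbb E_u\log\mathbb E_{\zeta,\zeta'}e^{u^2\zeta\cdot\zeta'}.$$
This tends to zero by dominated convergence, since $\zeta\cdot\zeta'$ is bounded and $\mathbb E(\zeta\cdot\zeta')^2=\|\Sigma\|_F^2$. As $P'=\mathcal N(0,I+\hat x\hat x^\top)$,
$$\mathcal I(ux)+{\rm KL}(P\|P')=\frac12\log(1+|\hat x|^2)+\frac12\operatorname{tr}\Sigma-\frac{\hat x^\top\Sigma\hat x}{2(1+|\hat x|^2)}.$$
The last term is at most $\|\Sigma\|_F/2$ in absolute value. $\square$

For a function $f$ on $[0,1]$, put $f^*(a)=\max_q\{f(q)-a(1-q)/2\}$. This function is convex and $\frac12$-Lipschitz. If $f$ is concave with slopes in $[-A/2,0]$, then its supporting lines give
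$$f(q)=\min_{a\in[0,A]}\{f^*(a)+a(1-q)/2\}.\tag{9}$$
We write $e_r^*(s,b)$ and $\iota^*(a,b)$ for the transforms of $e_r(s,\cdot)$ and $\iota(\cdot,b)$.

**Lemma 11 (Concavity).** *Formula (9) applies to $e_r(s,\cdot)$ when $A\ge s$. The function $\iota(\cdot,b)$ is continuous, concave and non-increasing. For smooth $\varphi$, (9) applies to it when $A\ge b\|\varphi'\|_\infty^2$. Finally,*
$$\iota(m,b)=\min_q\{D(q,m)+b(1-q)/2\}.$$

*Proof.* The first claim follows by differentiation. The last is Legendre duality, because (8) shows that $\iota(m,\cdot)$ is concave with slopes in $[0,1/2]$.

Let $\varphi$ be smooth, let $(Z_t)$ be a Brownian motion, and let $p_t(y\mid z)$ be the density of $\sqrt b\,\varphi(Z_1)+g$ given $Z_t=z$. Itô's formula gives
$$\partial_m\iota(m,b)=-\frac12\mathbb E\int\frac{(\partial_zp_m(y\mid Z_m))^2}{p_m(y\mid Z_m)}\,dy .$$
Both $p_t(y\mid Z_t)$ and $\partial_zp_t(y\mid Z_t)$ are martingales, and $(u,v)\mapsto v^2/u$ is convex. The expectation is therefore non-decreasing in $m$, and at most its terminal value $b\,\mathbb E\varphi'(g)^2$. General $\varphi$ follows by approximation, which is uniform in $m$ by Lemma 9. $\square$

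## Appendix B. Replacement of probes and overlap concentration

**Proof of Lemma 5.** Let $K_0>0$ bound the information of every probe. Fix $\omega>0$ and put $p_0=2K_0n/\omega$. Define
$$G_k=\inf_{a_1,\dots,a_k,\ p\in\mathbb N}\Big\{\sum_{t\le k}\Gamma_t(a_t)+I\Big(\sum_{t\le k}S_{a_t}+\sum_{t>k}P_t+pP_*\Big)+\frac\omega{2n}(p-p_0)^2\Big\}.$$
Then $G_0$ and $G_{n'}$ are within $O(n/\omega+1)$ of the two quantities that we must compare.

Suppose that $p$ is optimal for a given choice of the other probes. Comparison with $p\pm1$ gives $(p_0-1)/2\le p\le p_0+1/2$. Remove any one of the other probes. We claim that the resulting state is stable.

After the removal, $p$ is still optimal up to an additive $K_0$. Let $u(j)$ be the information of $P_*$ given the remaining probes and $j$ copies of $P_*$. Put $s=\omega(p_0-p)/n$. For $1\le t\le p$, comparison with $p-t$ and with $p+2t$ gives
$$u(p-1)\le\frac1t\sum_{j=p-t}^{p-1}u(j)\le s+\frac{\omega t}{2n}+\frac{K_0}t,$$
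$$\frac{u(p-1)+u(p+t)}2\ge\frac1{2t}\sum_{j=p}^{p+2t-1}u(j)\ge s-\frac{\omega t}n-\frac{K_0}{2t},$$
where we used that $u$ is non-increasing. Hence $u(p-1)-u(p+t)\le3\omega t/n+3K_0/t$. Taking $t=\lceil\delta n\rceil$ proves the claim.

Take a point within $1/n$ of the infimum $G_{k-1}$, with $p$ optimal. Remove $P_k$, and insert a surrogate that is nearly optimal for the resulting stable state. The hypothesis gives $G_k\le G_{k-1}+\varepsilon+o(1)$. Starting instead from $G_k$, and exchanging $S_{a_k}$ for $P_k$, gives $G_{k-1}\le G_k+\varepsilon+o(1)$.

These errors are uniform in $k$, since the argument applies to the worst $k$ for each $n$. Sum over $k$, let $n\to\infty$, and then let $\omega\to\infty$. $\square$

The *free entropy* $F$ of a state is the logarithm of the density of the observations with respect to pure noise, given the revealed design.

**Lemma 12 (Overlap concentration).** *Let $x=x(\theta)$ satisfy $\mathbb E|x|^4=O(n^2)$, and let $P_*$ have signal $x/\sqrt n$. Let $\mathcal P$ be stable. Suppose that $\operatorname{Var}F=o(n^2)$ for $\mathcal P$, and also after adding the signal $\sqrt\delta\,x$, for each fixed $\delta$. Then the posterior mean $\hat x$ and covariance $\Sigma$ satisfy*
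$$\mathbb E\|\Sigma\|_F=o(n),\qquad\mathbb E\big||\hat x|^2-\mathbb E|\hat x|^2\big|=o(n).$$
*Moreover, a probe with signal $\sqrt{a/n}\,x$ has information $a\,\mathbb E\operatorname{tr}\Sigma/(2n)+o(1)$ given $\mathcal P$, uniformly for bounded $a$.*

*Proof.* Observe in addition $sx+Z_s$, where $(Z_s)$ is a Brownian motion. Let $\hat x_s$, $\Sigma_s$ and $F_s$ be the resulting quantities, and put $v(s)=\mathbb E\operatorname{tr}\Sigma_s/n$. By (8), for $0\le s\le\delta$,
$$\mathbb E|\hat x_s-\hat x|^2/n=v(0)-v(s)\le2\Delta_\delta .$$
Together with (8), this gives the last claim.

Again by (8), some $s\le\delta$ has $\mathbb E\|\Sigma_s\|_F^2\le Cn/\delta$. The law of total covariance then gives $\mathbb E\|\Sigma\|_F\le\sqrt{Cn/\delta}+2n\Delta_\delta$.

Finally, if $\tilde Z$ is the innovation Brownian motion, Itô's formula gives
$$F_\delta-F_0=\int_0^\delta\hat x_s\cdot d\tilde Z_s+\frac12\int_0^\delta|\hat x_s|^2ds .$$
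The stochastic integral is $O(\sqrt n)$ in $L^2$. The second term is within $C\delta n\sqrt{\Delta_\delta}$ of $\delta|\hat x|^2/2$ in $L^1$. The left side is within $o(n)$ of its mean. Divide by $\delta n$, let $n\to\infty$, and then let $\delta\to0$. $\square$

## Appendix C. Details for the proof of Proposition 6

Here $c\to\infty$, and the errors absorb the difference between $M/c$ and $\alpha$. Let $\hat X_k$ be the mean of $\pi_k$. Put
$$\zeta_k=X_k-\hat X_k,\qquad q_k=\frac{|\hat X_k|^2}M,\qquad\bar q=\frac1c\sum_kq_k,\qquad\sigma^2=\frac{\mathbb E|\zeta_1|^2}M .$$
Let $p_k$ be the symmetrized empirical law of the entries of $\hat X_k$. It has variance $q_k$. Given these laws, let $A\in\mathbb R^{M\times c}$ have independent entries $A_{\mu k}\sim p_k$. Let $\gamma\in\mathbb R^M$ be a hidden standard Gaussian vector.

**Lemma 13 (Gaussian equivalence).** *The quantity $J_{\rm unit}$ changes by $o(M)$ if the activation vector is replaced by*
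$$S=\varphi\big(Aw/\sqrt c+\sigma\gamma\big)$$
*and the side information $(\pi_k)$ is replaced by $(p_k)$ and $A$.*

*Proof.* Since $\varphi$ is Lipschitz, Lemma 9 allows us to move the pre-activation vector by $o(M)$ in mean squared norm. We do so twice.

*The unknown part.* Fix $s,\tau>0$ and let $\mathcal G=(w,\pi_1,\dots,\pi_c)$. Put
$$Y_k=\sqrt s\,g+\frac1{\sqrt c}\sum_{t\le k}w_t\zeta_t,\qquad v_k=s+\frac{(k-1)\sigma^2}c .$$
The conditional differential entropy of $Y_k$ exceeds that of $Y_{k-1}$ by $I(\zeta_k;Y_k\mid\mathcal G)$. Let $\zeta_k'$ be a conditionally independent copy of $\zeta_k$. The Donsker–Varadhan inequality, followed by Jensen's inequality, gives
$$I(\zeta_k;Y_k\mid\mathcal G)\ge\mathbb Ef(\zeta_k,Y_k)-\mathbb E\log\mathbb E\big[e^{f(\zeta'_k,Y_k)}\mid w_k\big].\tag{10}$$
We choose
$$f(\zeta,y)=\frac{\mathbf 1\{|w_k|\le\tau\}}{v_k}\Big(\frac{w_k\,\zeta\cdot y}{\sqrt c}-\frac{w_k^2|\zeta|^2}{2c}\Big).$$
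The first term of (10) is $\mathbb E[w_k^2\mathbf 1\{|w_k|\le\tau\}]\,M\sigma^2/(2cv_k)$.

For the second term, take a vector $z$ with $|z|=O(1)$. Sign invariance and $\cosh t\le e^{t^2/2}$, followed by permutation invariance, give
$$\mathbb Ee^{w_1z\cdot\zeta_1/\sqrt c}\le\mathbb E\Big(1-\frac1c\sum_\mu z_\mu^2\zeta_{1\mu}^2\Big)^{-1/2}=1+\frac{\sigma^2|z|^2}{2c}+O(c^{-2}).$$
Thus $\mathbb Ee^{z\cdot Y_{k-1}}\le e^{v_k|z|^2/2+O(1/c)}$. Apply this with $z=w_k\zeta_k'/(v_k\sqrt c)$, noting that $Y_{k-1}$ is independent of $(w_k,\zeta_k,\zeta_k')$. For $|w_k|\le\tau$ we obtain
$$\mathbb E\big[e^{f(\zeta_k',Y_k)}\mid w_k\big]\le e^{O(1/c)}\,\mathbb E\big[e^{w_k^2\zeta_k\cdot\zeta_k'/(cv_k)}\mid w_k\big]=1+o(1).$$
The last step holds because $\zeta_k\cdot\zeta_k'/c$ is bounded and, by admissibility, tends to zero in $L^2$.

Sum (10) over $k$ and let $\tau\to\infty$ after $c$. The total entropy gain is at least $\frac M2\log(1+\sigma^2/s)-o(M)$. Since $\mathbb E|Y_c|^2=M(s+\sigma^2)$, this means
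$$\mathbb E\,{\rm KL}\big({\rm Law}(Y_c\mid\mathcal G)\,\|\,\mathcal N(0,(s+\sigma^2)I)\big)=o(M).$$
Apply Talagrand's inequality and let $s\to0$. We obtain a coupling, with $\gamma$ independent of $\mathcal G$, in which $\mathbb E|c^{-1/2}\sum_kw_k\zeta_k-\sigma\gamma|^2=o(M)$. After this replacement, only the means $\hat X_k$ matter in the side information.

*The known part.* Given $p_k$, the vector $\hat X_k$ is a uniform signed permutation of a fixed vector. Couple it with column $k$ of $A$ by giving them the same signs and the same ordering of absolute values, with ties and signs of zeros chosen at random.

The empirical law of $M$ independent samples on $[0,B]$ has expected $W_1$ error at most $B/\sqrt M$. Its expected $W_2^2$ error is therefore at most $B^2/\sqrt M$. Hence $\mathbb E|\hat X_k-A_{\cdot k}|^2\le B^2\sqrt M$. Since $w$ is centred and independent of both matrices, the pre-activations differ by at most $B^2\sqrt M$ in mean square. Apply Lemma 9 with both matrices as side information. $\square$

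Admissibility gives $\bar q+\sigma^2\to1$ in probability. From now on we may therefore fix deterministic laws $p_k$ with $\bar q+\sigma^2\to1$. Let $x=(\sqrt{\alpha q_k}\,w_k)_{k\le c}$.

**Lemma 14 (Free entropy concentration).** *Let the signal $T$ consist of bounded multiples of $w$, of $x$ and of the entries of $S$, together with $O(M)$ edge probes on $S$ with bounded parameters. With $A$ as the design, $\operatorname{Var}F=O(M)$.*

*Proof.* Given $A$, the free entropy is a function of the Gaussian variables $w,\gamma,u,g$, where $u$ collects the hidden variables of the edge probes. Its gradient in $g$ is the posterior mean $\hat T$. Its gradient in $(w,\gamma,u)$ is $(\nabla T)^\top\hat T$, and
$$\|\nabla T\|\le C\big(1+|u|/\sqrt M\big)\big(1+\|A\|/\sqrt c\big).$$
A matrix with independent, centred, bounded entries has $\mathbb E\|A\|^4\le C(M+c)^2$ (Vershynin, 2018, Theorem 4.4.5). Also $\mathbb E|\hat T|^4\le\mathbb E|T|^4=O(M^2)$. The Poincaré and Cauchy–Schwarz inequalities give $\mathbb E\operatorname{Var}(F\mid A)=O(M)$.

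Next, $\mathbb E[F\mid A]$ equals $\frac12\mathbb E[|T|^2\mid A]$ minus the information of $T$ at that value of $A$. Row $\mu$ of $A$ affects only the coordinates of $T$ proportional to $S_\mu$, and their total second moment is $O(1)$. Deleting these coordinates changes both terms by $O(1)$. So does resampling the row, and Efron–Stein gives $\operatorname{Var}\mathbb E[F\mid A]=O(M)$. $\square$

Several Gaussian observations of the same vector can be merged into one. Lemma 14 therefore verifies the hypothesis of Lemma 12 in the two steps below. In both we apply Lemma 5 with $n=M$ and $\varepsilon=0$. Set $b_{\max}=\Lambda+\Lambda^2$ and $a_{\max}=b_{\max}\|\varphi'\|_\infty^2$.

**Step 1: a Gaussian observation of $S$.** Fix $b\le b_{\max}$. The hidden variable is $w$ and the background is $\sqrt r\,w+g$. The probes to be replaced are the $M$ examples, each with design $A_{\mu\cdot}$ and signal $\sqrt b\,S_\mu$. The probe $P_*$ has signal $x/\sqrt M$. The surrogates have signals $\sqrt{a/M}\,x$, for $a\in[0,a_{\max}]$.

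In a stable state, pass to a subsequence along which $\mathbb E|\hat x|^2/M\to m\in[0,1]$. By Lemma 12, independent posterior samples satisfy $c^{-1}\sum_kq_kw^1_kw^2_k\to m$ in probability. Each sample has the prior law, so $\max_k|w_k^i|/\sqrt c\to0$ and $c^{-1}\sum_kq_k(w_k^i)^2-\bar q\to0$.

A new row of $A$ is independent of these samples. By Lindeberg's theorem, the pre-activations of any finite number of samples, each with its own $\gamma_\mu$, converge jointly to $(\sqrt m\,V+\sqrt{1-m}\,V_i')_i$. Hence the posterior law of the new pre-activation converges in distribution to $\mathcal N(\sqrt m\,V,1-m)$. By Lemma 9, the new example has information $\iota(m,b)+o(1)$.

By Lemma 12, a surrogate has information $a(\bar q-m)/2+o(1)$. Formula (9) now verifies the hypothesis of Lemma 5 with the convex cost $\iota^*(a,b)+a(1-\bar q)/2$.

Surrogates with mean parameter $a$, together with the background, have information $\frac12\sum_k\log(1+r+\alpha aq_k)$. By convexity of the cost, it is optimal to give them all the same parameter. Therefore
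$$\frac1M\mathcal I\big((\sqrt r\,w,\sqrt b\,S)\mid A\big)=\min_a\{\iota^*(a,b)+\bar e(a)\}+o(1),\qquad\bar e(a)=\frac1M\sum_{k\le c}e_r(\alpha a,q_k).\tag{11}$$
The argument allows $b$ to vary with $c$, so the error is uniform in $b$.

**Step 2: the edge probes of the bundle.** Now the hidden variable is $(w,\gamma)$. The background is $A$, $\sqrt r\,w+g$ and $\sqrt{b_0}\,S+g$. The probe $P_*$ has signal $S/\sqrt M$, and the surrogates have signals $\sqrt{b/M}\,S$, for $b\in[0,\Lambda]$.

We have $\mathbb E|S|^2/M\to1$. In a stable state, pass to a subsequence along which $\mathbb E|\hat S|^2/M\to q$. By Lemmas 10 and 12, edge probe $t$ has information $e_{r'}(s_t,q)+o(1)$, and a surrogate has information $b(1-q)/2+o(1)$. By (9), Lemma 5 applies with costs $e^*_{r'}(s_t,b)$.

After the replacement only Gaussian observations of $S$ remain, and (11) gives
$$\frac{J_{\rm unit}}M=\min_a\{\Gamma(a)+\bar e(a)\}+o(1),\tag{12}$$
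where
$$\Gamma(a)=\min_{b_1,\dots,b_K\in[0,\Lambda]}\Big\{\frac1M\sum_te^*_{r'}(s_t,b_t)+\iota^*\Big(a,\ b_0+\frac1M\sum_tb_t\Big)\Big\}.$$
This function is $\frac12$-Lipschitz and does not depend on $\nu$.

By the law of large numbers, Lemma 10 and admissibility, $\bar e(a)-(c/M)J_{\rm edge}(\nu,\alpha a)\to0$ in probability, uniformly in $a$. Thus (12) proves (5).

Finally, apply (9) to $\iota(\cdot,b)$. Then use the last identity of Lemma 11, followed by (9) for each $e_{r'}(s_t,\cdot)$. This gives
$$\min_a\Big\{\Gamma(a)+\frac a2(1-m)\Big\}=\min_{(b_t)}\Big\{\frac1M\sum_te^*_{r'}(s_t,b_t)+\iota\Big(m,\ b_0+\frac1M\sum_tb_t\Big)\Big\}=\eta(m),\tag{13}$$
which is (4). The second equality does not require $\varphi$ to be smooth. $\square$

## Appendix D. Self-averaging of the posterior marginals

We prove Lemma 7. Here $c$ and $M$ are fixed, and constants may depend on them. Let $\mathcal F$ be the space of functions $f(x)=\mathbb E\psi(x+g)$ on $[-B,B]^M$, with $\psi$ bounded and measurable. This space is dense in the continuous functions, because a signed measure with vanishing Gaussian convolution is zero.

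**Part 1.** Condition on the data of the state and on the indices of $c$ new copies of $P_*$. By the chain rule, the expected relative entropy between the joint law of their outputs and the product of its marginals is at most $c\Delta_\delta$ for large $N$. It therefore tends to zero. By Pinsker's inequality, posterior expectations of $\prod_kf_k(X_{j_k})$ factorize asymptotically for $f_k\in\mathcal F$. Density and compactness give the statement in $W_2$.

**Concentration of the free entropy.** Take $\psi$ with values in $[1/4,3/4]$, and let $f\in\mathcal F$ be the corresponding function. A *binary test* reveals a uniform index $j$ and a bit with mean $\psi(X_j+g)$. It is a degraded copy of $P_*$. We claim that the free entropy of the state, with or without $O(N)$ binary tests, has variance $O(N)$.

Write each weight below layer $\ell$ as a known conditional mean plus an independent Gaussian remainder. Integrate out the private hidden variables of each probe. Counting the tests and the background observations of rows as probes, we get
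$$F=\log\mathbb E_{\rm remainders}\prod_P\mathcal L_P(X;y_P),$$
where $\mathcal L_P$ is the likelihood ratio of probe $P$ at its output $y_P$.

Uniformly in the bounded array $X$, we have $|\log\mathcal L_P|\le C(1+|y_P|^2)$. The upper bound follows by completing the square and the lower bound from Jensen's inequality. In turn, $1+|y_P|^2$ is bounded by a polynomial in the probe's own Gaussian variables, which are independent of the graph.

Apply Efron–Stein with one block of variables for each input row, each unit below layer $\ell$, and each probe. Resampling a probe changes one factor. Resampling an input row or a unit changes only the factors of probes that read it or one of its descendants. The number of such probes has bounded second moment, since the depth is finite and each generation is dominated by a sum of binomial variables with bounded mean. Each of the $O(N)$ blocks thus contributes $O(1)$, which proves the claim.

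**Part 2.** Add $n'=\lceil\delta N\rceil$ binary tests, one at a time. Let $H_2$ be the binary entropy, and let $H^{(t)}$ be the value of $N^{-1}\sum_jH_2(\pi_j(f))$ after $t$ tests.

Given the state, minus the log-probability of the outcomes equals $\sum_{t<n'}H^{(t)}$ plus a martingale with bounded increments. Up to a constant it is also a difference of two free entropies, so its fluctuations are $O(\sqrt N)$.

By data processing, a new test has conditional mutual information at most $\Delta_\delta$ with the earlier ones. Since $H_2$ is Lipschitz on $[1/4,3/4]$, Pinsker's inequality gives $\mathbb E|H^{(t)}-H^{(0)}|\le C\sqrt{\Delta_\delta}$. Therefore
$$\mathbb E\big|H^{(0)}-\mathbb EH^{(0)}\big|\le C\sqrt{\Delta_\delta}+\frac C{\delta\sqrt N},$$
and the left side tends to zero by stability.

By compactness, $N^{-1}\sum_j\delta_{\pi_j}$ converges in law along a subsequence to a possibly random $\nu$. For each $f$ as above, $\int H_2(\pi(f))\,\nu(d\pi)$ is almost surely constant. Take $f=\frac12+sf_1$ with $f_1\in\mathcal F$ and $s$ small, and use
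$$H_2\Big(\frac12+z\Big)=\log2-\sum_{p\ge1}\frac{(2z)^{2p}}{2p(2p-1)} .$$
It follows that all even moments of $\pi(f_1)$ under $\nu$ are deterministic. Adding constants to $f_1$ gives the odd moments too. Since $\mathcal F$ is a dense linear space, the Cramér–Wold theorem shows that $\nu$ is deterministic.

Because $\varphi$ is odd, the joint law of the activations and the observations is invariant under signed permutations of the examples. So the law of $\nu$ is invariant. Being deterministic, $\nu$ itself is invariant.

Finally, integrate the second identity in (8) over $b_j\in[0,c^{-1/2}]$. This gives $\mathbb E\|\operatorname{Cov}\pi_j\|_F^2\le B^2M\sqrt c$ in every state, and the bound passes to the limit. $\square$

## Appendix E. Details for Corollary 2 and Theorem 3

**Proof of Corollary 2.** By (8), $I(W;\mathcal D_r)/(NM)$ is concave in $r_\ell$. Its derivative is $c/(2M)$ times one minus the overlap in the statement. When concave functions converge, the limit points of their derivatives lie between the one-sided derivatives of the limit. By Theorem 1, these are the extreme values of $(1-Q_\ell)/(2\alpha)$ over minimizers of the perturbed potential. As $r\downarrow0$, those minimizers accumulate only at minimizers of $\Phi$, by lower semicontinuity.

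The examples are i.i.d. given the weights and the graph, so $I(W;\mathcal D)$ is concave in $M$. Its increments are the informations in (1). The same argument applies to the concave function $\alpha\mapsto\alpha\min\Phi$. It is differentiable outside a countable set, and its derivative there is the right side of (1). $\square$

**Proof of Lemma 8.** Let $S=\operatorname{sign}(\sqrt m\,V+\sqrt{1-m}\,V')$. Then $\mathbb E[\mathbb E[S\mid V]^2]=\kappa(m)$ and $D(1,m)=H(S\mid V)$. Monotonicity and continuity in $m$ follow from Lemma 11 and (3).

(a) By (8), $\partial_b\iota(m,0)=(1-\kappa(m))/2$ and $\partial_b^2\iota\ge-1/2$. Hence $D(q,m)\ge\sup_b\{b(q-\kappa(m))/2-b^2/4\}$, which is the first bound. The inequality $\iota(0,b)\le\frac12\log(1+b)$ gives $D(q,0)\le R(q)$.

Pinsker's inequality gives $\log2-H(S\mid V)\ge\kappa(m)/2\ge m/\pi$. Also, $\mathbb P(S=1\mid V)$ is the Gaussian distribution function at $V\sqrt{m/(1-m)}$. The corresponding binary entropy is an integrable function of this argument, so $H(S\mid V)\le C\sqrt{1-m}$.

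(b) Concavity and $\iota(1,b)=0$ give $\iota(0,b)-\iota(m,b)\le m\min\{b/2,\log2\}$. This proves the upper bound for $q\ge1/2$. For $q<1/2$, the linear estimator shows that $2\partial_b\iota(0,b)\le1/(1+b)$. The supremum defining $D(q,0)$ is therefore attained at some $b\le q/(1-q)\le2q$, and the upper bound follows.

For the lower bound, the squared correlation of $V$ with $\sqrt b\,S+g$ is $2mb/(\pi(1+b))$. Since $V$ is Gaussian,
$$\iota(0,b)-\iota(m,b)=I(V;\sqrt b\,S+g)\ge\frac{mb}{\pi(1+b)} .$$
In the supremum defining $D(q,m)$, the values $b\ge q/4$ thus contribute at most $D(q,0)-qm/16$. The values $b<q/4$ contribute at most $bq/2\le q^2/8$, which is at most $D(q,0)-q^2/8$ by (a).

(c) By (3), the difference is at most $Ce^{-b/4}+b(1-q)/2$ for every $b$. Take $b=4\log\frac1{1-q}$.

(d) Put $\delta=1-m$. On the event $|V|\le\sqrt\delta$, both values of $S$ have conditional probability bounded below. Hence $\iota(m,1)\ge\sqrt\delta/C$ and $D(q,m)\ge\sqrt\delta/C-0.55\,\delta$. This settles the case of small $\delta$. For the remaining $\delta\le1/2$, we have $1-\kappa(m)\ge0.9\sqrt\delta$ and $1.1\,\delta\le0.78\sqrt\delta$. Then (a) bounds $D(q,m)$ below by a positive constant. $\square$

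**Proof of Theorem 3, part 4.** By part 1, every minimizer has $Q_1=0$. Let $W,W'$ be independent samples from the posterior given $\mathcal D$. Let $w,w'$ be their weights at a fixed unit of the first layer. The quantity
$$\mathbb E(w\cdot w')^2=\mathbb E\big\|\mathbb E[ww^\top\mid\mathcal D]\big\|_F^2$$
can only increase if $\mathcal D$ is replaced by $\mathcal D_r$.

Take all $r_\ell$ equal to $r$, uniform on $[0,r_0]$, and write $\mathbb E[ww^\top\mid\mathcal D_r]=\Sigma+\hat w\hat w^\top$. By (8), applied to all the weights, and by symmetry among units, $\mathbb E\|\Sigma\|_F^2\le Lc/r_0$. By Corollary 2, $\mathbb E|\hat w|^2/c$ vanishes in the dense limit followed by $r_0\to0$. Since $\mathbb E|\hat w|^6=O(c^3)$, so does $\mathbb E|\hat w|^4/c^2$. Hence $w\cdot w'/c\to0$ in probability.

For a unit $i$, let $\rho_i$ be the correlation, over a fresh input, of its activations under $W$ and $W'$. With probability tending to one, its ancestors form a tree. Given the weights, the pairs of activations of its parents are then independent, centred and $\pm1$-valued. Both $W$ and $W'$ have the prior law, so Lindeberg's theorem gives
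$$|\rho_i|\le\Big|\frac1c\sum_kW_{ik}W'_{ik}\,\rho_{j_k}\Big|+o(1)$$
in probability, where $\rho_j=1$ for inputs.

In the first layer the right side tends to zero, by the previous paragraph. In a higher layer, the expectation of the absolute sum is at most $\sqrt3\,(\mathbb E\rho_{j_1}^2)^{1/2}$. Let $d_j$ be the number of edges leaving unit $j$. By symmetry among the units of the parent layer,
$$\mathbb E\rho_{j_1}^2=\mathbb E\big[(d_j/c)\rho_j^2\big]\le\sqrt2\,\big(\mathbb E\rho_j^2\big)^{1/2}.$$
By induction, $\rho_i\to0$ in every layer.

For an output unit, $\mathbb E\rho_i$ is the second moment of $\hat y=\mathbb E[Y_{{\rm new},i}\mid X^{(0)}_{\rm new},\mathcal D]$. The least error probability is $(1-\mathbb E|\hat y|)/2$, and it therefore tends to $1/2$. $\square$
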